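\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\Pr}{\mathbf{P}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Nul}{Nul}
\DeclareMathOperator{\dfc}{def}
\DeclareMathOperator{\score}{score}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\load}{load}

\begin{document}

\title{Beating greedy in parallel: optimal approximation for\\ submodular maximization in matchoids}
\author{Claude}
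\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For maximizing a monotone submodular function over a $p$-matchoid, Chekuri and Quanrud showed that the greedy ratio $1/(p+1)$ can essentially be attained in polylogarithmically many adaptive rounds. We show that for large $p$ the best ratio available to any efficient sequential algorithm can be attained as well. For every $\eps>0$ and all sufficiently large $p$, we give a randomized $\frac{4-\eps}{p}$-approximation with $O(\log^3 n)$ rounds of value and rank queries, polylogarithmic depth and polynomial work. By a lower bound of Hajiaghayi and Mittal, the constant $4$ cannot be improved with polynomially many queries, regardless of adaptivity. The result covers intersections of $p$ matroids and weighted $p$-set packing.
\end{abstract}

\section{Introduction}

Matchoids and submodular functions give a common language for a large class of packing problems. A \emph{$p$-matchoid} is a collection of matroids $\cM_i$ on subsets $\cN_i$ of a ground set $\cN$, where each element lies in at most $p$ of the $\cN_i$. A set is independent if it is independent in each of the matroids. Intersections of $p$ matroids and matchings in hypergraphs of rank $p$ are the standard examples. A submodular function $f$ is an objective with diminishing returns. (Appendix~\ref{app:prelim} has the definitions.) When $f$ is monotone, the greedy algorithm finds an independent set of value at least $\OPT/(p+1)$, where $\OPT$ is the maximum of $f$ over independent sets~\cite{fnw}.

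Greedy is no longer the best sequential algorithm. For $p\ge2$, local search gives nearly $1/p$ for submodular objectives and nearly $2/p$ for cardinality~\cite{lsv10,lsv13}. After the advances in~\cite{st25,fw26}, Singer and Thiery~\cite{st26} reached $(2-o(1))/p$ for monotone submodular objectives as $p$ grows. For linear objectives, Hajiaghayi and Mittal~\cite{hm26} recently obtained $(4-o(1))/p$ and proved that the constant $4$ is optimal.

Parallel algorithms have not kept up. The \emph{adaptivity} of an algorithm, a measure introduced to submodular maximization by Balkanski and Singer~\cite{bs18}, is the number of batches in which it submits its queries. For one matroid, the optimal ratio $1-1/e$ can be approached with polylogarithmically many batches of value queries~\cite{cq19,brs19,env19}. For $p$-matchoids, Chekuri and Quanrud~\cite{cq19} obtained $(1-\eps)/(p+1)$ in $O(\eps^{-2}\log^2n)$ rounds, and Balkanski, Rubinstein and Singer~\cite{brs19} obtained similar results. For $p\geq 3$ we know of no algorithm of polylogarithmic adaptivity that beats greedy by a constant factor, even for linear objectives. It has thus been open whether parallelism costs a constant factor in the approximation. We show that it does not.

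We use the model of~\cite{cq19}. There is a value oracle for $f$ and a rank oracle for each $\cM_i$, and queries of both kinds count toward adaptivity. Depth and work are measured on a PRAM with unit-cost arithmetic and oracle calls. Let $n=|\cN|$.

\begin{theorem}\label{thm:main}
For every $\eps>0$ there is a $p_0$ such that the following holds for all $p\ge p_0$. Given a $p$-matchoid and a normalized monotone submodular function $f$, a randomized algorithm computes an independent set $I$ such that, with high probability,
\[
f(I)\ \ge\ \frac{4-\eps}{p}\,\OPT .
\]
It has $O(\log^3n)$ adaptive rounds, $\log^{O(1)}n$ depth, and $n^{O(1)}$ work and queries. The hidden constants depend only on $\eps$.
\end{theorem}

\begin{remark}
The ratio is optimal up to $\eps$. For every $\eps>0$ and all large $p$, no randomized algorithm with polynomially many independence queries achieves $(4+\eps)/p$ for the intersection of $p$ matroids, even for the objective $|I|$~\cite[Theorem~1.5]{hm26}. A rank query can be simulated by $n$ independence queries, so this bound applies in our model. For fixed $p$, $\Omega(\log n/\log\log n)$ rounds are necessary~\cite{bs18}.
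\end{remark}

For set packing, the oracles are easy to evaluate in parallel.

\begin{corollary}
For every $\eps>0$ and all large $p$, weighted $p$-set packing has a randomized $\frac{4-\eps}{p}$-approximation with polylogarithmic depth and polynomial work.
\end{corollary}

Here too the constant is optimal, unless $\mathrm{NP}\subseteq\mathrm{BPP}$~\cite[Theorem~1.3]{hm26}.

\begin{remark}
Theorem~\ref{thm:main} is asymptotic in $p$. The threshold $p_0$ and the exponent of the work are very large, and we obtain nothing new for small $p$. Compared with~\cite{cq19}, we use one more logarithmic factor of adaptivity and do not treat non-monotone functions.
\end{remark}

\subsection{Overview of techniques}

The constant $4$ comes from an argument of Hajiaghayi and Mittal~\cite{hm26}, which we first recall for unit weights and pairwise conflicts. Let $x$ be a fractional solution of size $W$ whose average degree in the conflict graph is at most $p$. A quadratic potential in a vector $z$ starts at about $W/p$ when $z=x/p$. Taking a small set $P$ removes its neighbors from $z$. At a stationary $z$ this costs about $t\alpha$ per element of $P$. Here $t$ is the neighborhood's mass per element, and $\alpha$ is the fraction of the neighbors' degree that stays inside the neighborhood. A large independent set $P'$ chosen inside that neighborhood has $t'\lesssim1-\alpha$. Along a sequence $P,P',\dots$ the value $t$ cannot keep decreasing, so some set costs about $t(1-t)\le1/4$ per element or less.

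To use this in parallel, we must prepare in advance the sets that the rounding may want. Sets that look good one at a time can be jointly dependent in a matroid, or jointly redundant for $f$. We handle this in three steps.

First, we grow a measure on all small sets at once, by doubling. A set stops growing when it interacts too much with a random sample of the measure, or when it exhausts the capacities given by $x$. After $O(\log n)$ rounds, either the measure covers the neighborhoods of interest, or the uncovered part gives a linear inequality that separates $x$ from the optimum by a constant margin. Because the inequality is linear in $x$, $O(\log n)$ multiplicative updates of $x$ suffice.

Second, we draw a Poisson sample of \emph{offers} from the measure and run the rounding in a constant number of batches. Stationarity is needed only on average, so a constant number of simultaneous gradient steps restores it.

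Third, we must turn a conflict-free selection into an independent set, although matroids have circuits of every size. We join two elements when they are likely to be parallel after contracting a random sample, and show that these edges explain almost all dependencies among the offers. The key observation is that the samples in which no single offer is responsible for a dependency form a $2$-intersecting family, and such families have small measure.

\subsection{Further discussion and related work}

From~\cite{hm26} we take the quadratic potential with its penalty term, the descent through neighborhoods, the round-or-cut structure, and the use of weight classes separated by gaps. Their matchoid algorithm also draws Poisson offers as random subsets of larger sets, and repairs the result with the help of a denser sample. Their algorithm is sequential and has a linear objective. Our contributions are the doubling construction with its cuts, the treatment of submodular objectives, the batched rounding, and the analysis of the repair through intersecting families. We prove everything that we use from their approach.

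The potential goes back to Motzkin and Straus~\cite{ms65}. Testing against a random sample and then pruning is the idea behind the greedy sampling of~\cite{cq19}. Simultaneous multiplicative increments are standard for parallel packing problems~\cite{young}. The boosters of Section~\ref{sec:repair} are in the spirit of the sharp threshold theorems of Friedgut and Bourgain~\cite{f99}. Rank oracles cannot be replaced by independence oracles, for which even finding a base of one matroid takes polynomially many rounds~\cite{kuw}. For two matroids and the cardinality objective, see~\cite{cck,bt24}.

\paragraph{Organization:}
Section~\ref{sec:blocks} defines instances with a bounded range of weights and analyzes the samples. Section~\ref{sec:iterate} gives the main loop. Sections~\ref{sec:select} and~\ref{sec:repair} give the rounding. Section~\ref{sec:amplify} removes the bound on the weights, and Section~\ref{sec:impl} covers estimation and depth. Definitions and cited tools are in Appendix~\ref{app:prelim}.

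\paragraph{Notation:}
We write $f_R(Q)=f(R\cup Q)-f(R)$, and $x(U)=\sum_{e\in U}x_e$ for a vector $x$. We may assume that every element lies in some $\cN_i$. Let $r_i(Q)$ be the rank of $Q\cap\cN_i$ in $\cM_i$, and let $r=\sum_ir_i$, so that $r(Q)\le p|Q|$. The \emph{nullity of $Q$ over $R$} is
\[
\nul_i(Q\mid R)=|Q\cap\cN_i|-r_i(Q\cup R)+r_i(R),\qquad \nul=\textstyle\sum_i\nul_i .
\]
It is nondecreasing in $Q$ and in $R$. If $Q_1,\dots,Q_m$ are disjoint and their union $Q$ is independent in $\cM_i$, then submodularity gives
\begin{equation}\label{eq:nul}
\textstyle\sum_j\nul_i(Q_j\mid R)\le\nul_i(Q\mid R)\le r_i(R).
\end{equation}

\section{Sampling blocks}\label{sec:blocks}

Fix $\eps\in(0,1/100)$, an integer $h\ge1$, and a set of at most $h$ weights in $[1,B]$, where $B=(1+\eps)^h$. An \emph{item} $e$ is an element together with one of these weights $w_e$. Let $V$ be the set of items. Ranks and $f$ are evaluated on the underlying elements, so items on the same element are parallel. A \emph{witness} is an independent set $O\subseteq V$ with $w(P)\le f(P)$ for all $P\subseteq O$. Let $\score(I)=f(I)-\eps|I|$.

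\begin{theorem}\label{thm:flat}
For $p$ large in terms of $\eps$ and $h$, there is a randomized algorithm with $O(\log^2n)$ adaptive rounds that, with high probability, returns an independent set $I$ with $\score(I)\ge(4-O(\eps))\,w(O)/p$ for every witness $O$.
\end{theorem}

Throughout, $O(\eps)$ hides absolute constants. Other asymptotic notation hides constants that may depend on $\eps$ and $h$, but not on $p$ or $n$.

The algorithm records independent \emph{candidates}, starting with $\emptyset$ and the singletons, and returns the one of highest score. Let $O$ be a witness of maximum weight, which we may assume is nonempty. We try all powers $W\le Bn$ of $1+\eps$ in parallel, and analyze the run with $W\le w(O)<(1+\eps)W$. We \emph{win} if some candidate has score at least $(4-O(\eps))W/p$. A singleton wins unless $W\ge p/4$ and every independent singleton has value at most $8W/p$, so we assume both. Then all scores are at most $8nW/p$. Hence a random candidate with \emph{expected} score $(4-O(\eps))W/p$ wins with high probability if we draw it polynomially many times in parallel, which we always do.

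\paragraph{Constants:}
Let $D=2B/\eps$ and $\Lambda=1+D/\eps$. Let $J$ be the least integer with $\Lambda(1+\eps)^{-J}<1/(4\sqrt B)$. Define
\[
s_0=1,\quad\sigma_0=\frac{\eps^2}{4B},\qquad
\sigma_{j+1}=\frac{\sigma_j\eps^2}{32BhDs_j},\quad
s_{j+1}=\Big\lceil\frac{4\Lambda s_j}{\eps\sigma_{j+1}}\Big\rceil ,
\]
and let $s=s_J$, $\delta=\sigma_J$, $t_0=\lceil8/(\eps^2\delta)\rceil$, $\theta_0=1/(20s^2)$ and $\kappa=(J+1)sD$. Then choose the integers
\[
1/\lambda,\quad1/\xi,\quad K,\quad S,\quad t_1,\quad1/\theta,\quad t_3,\quad p
\]
in this order, each sufficiently large in terms of all earlier constants. Along the way, set
\[
M=K(J+1),\quad C=48M/\delta,\quad\eta=\frac{\eps}{t_0(J+1)S},\quad t_2=8t_1/\theta_0,\quad L=4S/\theta .
\]
Note that $M$ and $C$ do not depend on $S$.

\paragraph{Valid sets:}
A \emph{block} is a set of $S$ items, and a \emph{context} is a measure $\nu$ on blocks of total mass at most $M$. Let $R(t)$ be the Poisson sample in which each block $Q$ appears $t(W/p)\nu(Q)$ times in expectation. We also write $R(t)$ for the union of the sampled blocks. The \emph{deficit} of $Q$ over $R$ is
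\[
\dfc(Q\mid R)=\max_{P\subseteq Q}\big(w(P)-f_R(P)\big)\ge0 ,
\]
which is nondecreasing in $R$. A set $Q$ of at most $S$ items is \emph{$\alpha$-valid} for $\nu$ if
\begin{enumerate}[label=(V\arabic*),nosep]
\item $\Pr[\nul_i(Q\mid R(t_3))>0]\le\alpha/4$ for every $i$;
\item $\E\nul(Q\mid R(t))\le\alpha\,CtS|Q|$ for each $t\in\{4t_1,\,Lt_2,\,32St_3\}$;
\item $\E\dfc(Q\mid R(t_0))\le\alpha\,\eta|Q|$.
\end{enumerate}
We say \emph{valid} for $1$-valid, and call $Q$ \emph{safe} for $\nu$ if it is $\frac12$-valid for $2\nu$. These properties are preserved when $\nu$ decreases. In one round we can run a \emph{test} on all sets of size at most $S$. It accepts every safe set, and every set it accepts is valid for $2\nu+\nu'$ whenever $\nu'$ has mass at most $n^{-3}$ (Section~\ref{sec:impl}).

A context is \emph{regular} if it is a sum $\Delta_1+\dots+\Delta_m$ such that each block in the support of $\Delta_k$ is valid for $\Delta_1+\dots+\Delta_k$. We order a sample from such a context by the index $k$, breaking ties at random. By the Mecke formula, each sampled block then satisfies (V1)--(V3) with $R(t)$ replaced by the blocks that precede it. For the rest of this section, $\nu$ is regular.

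Let $\Nul(t)$ be the expected sum, over the blocks of $R(t)$, of the nullity of a block over its predecessors. This sum equals $\sum_{Q}\sum_i|Q\cap\cN_i|-r(R(t))$, so it does not depend on the order.

\begin{lemma}\label{lem:total}
$\Nul(t)\le t^2MCS^2\,W/p$ for each $t$ in \textup{(V2)}. Moreover,
\[
\textstyle\sum_Q\nu(Q)\,\E\nul(Q\mid R(2t_1))\le8t_1MCS^2 .
\]
\end{lemma}
\begin{proof}
There are at most $tMW/p$ blocks in expectation, and (V2) bounds the contribution of each by $CtS^2$. For the second claim, view $R(4t_1)$ as two copies of $R(2t_1)$, one after the other. The second copy contributes at least $2t_1W/p$ times the sum in question to $\Nul(4t_1)$.
\end{proof}

The next lemma shows that few sets can be dependent over the sample with constant probability.

\begin{lemma}\label{lem:robust}
Let $Q_1,\dots,Q_m$ have size at most $S$, and let $i_1,\dots,i_m$ be indices with $\Pr[\nul_{i_j}(Q_j\mid R(t))>0]\ge\beta$ for all $j$. Suppose that for each $i$, the sets $Q_j\cap\cN_i$ with $i_j=i$ are disjoint and their union is independent in $\cM_i$. Then $mS\le\Nul(kt)$ for every integer $k\ge2S/\beta$.
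\end{lemma}
\begin{proof}
Fix $i$. Let $Q$ be the union in the statement, and suppose it comes from $m_i$ sets. Let $R^1,\dots,R^k$ be independent copies of $R(t)$, with union $R$. By submodularity, $\sum_lr_i(Q\cup R^l)\ge(k-1)|Q|+r_i(R)$. Hence
\[
\textstyle\sum_l\nul_i(Q\mid R^l)\le|Q|+\sum_lr_i(R^l)-r_i(R).
\]
By \eqref{eq:nul}, the left side has expectation at least $k\beta m_i\ge2Sm_i$. On the right, $|Q|\le Sm_i$, and the remaining terms have expectation at most the contribution of $\cM_i$ to $\Nul(kt)$. Now sum over $i$.
\end{proof}

A sample has weight $O(W/p)$ in expectation, but its value could be much larger. In that case we win directly. Let $k=16Ct_1S^2$, rounded up, and let $\tau=4t_1/k$. The \emph{thin candidate} of $\nu$ is the union of the blocks of $R(\tau)$ that have nullity zero over their predecessors. It is independent.

\begin{lemma}\label{lem:thin}
If $\E f(R(2t_0))>\eta\delta W/8$, then the thin candidate has expected score at least $4W/p$.
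\end{lemma}
\begin{proof}
Fix a block $Q$ in the support of some increment. Let $\gamma_i$ be the probability that it has positive nullity in $\cM_i$ over its predecessors at intensity $4t_1$. Then $\gamma_i\le1/4$ by (V1), and $\sum_i\gamma_i\le4Ct_1S^2$ by (V2). The corresponding probability $\gamma_i'$ at intensity $\tau$ satisfies $(1-\gamma_i')^k\ge1-\gamma_i$, so $\gamma_i'\le2\gamma_i/k$. Thus $Q$ is kept with probability at least $1/2$.

Both the indicator of keeping $Q$ and the marginal value of $Q$ over its predecessors are nonincreasing in the set of predecessors. By submodularity and Harris's inequality, the candidate has expected value at least $\frac12\E f(R(\tau))$. By subadditivity this is at least $\E f(R(2t_0))/(2\lceil2t_0/\tau\rceil)=\Omega(W)$. The expected size is $O(W/p)$, and $p$ is large.
\end{proof}

\begin{lemma}\label{lem:safe}
If $\E f(R(2t_0))\le\eta\delta W/8$, then there is $O'\subseteq O$ with $|O\setminus O'|\le\delta W$ such that every subset of $O'$ of size at most $S$ is safe.
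\end{lemma}
\begin{proof}
Take a maximal family of disjoint unsafe subsets of $O$ of size at most $S$, and let $O'$ be the rest of $O$. We bound the total size of the family according to the condition that fails.

For (V1), Lemma~\ref{lem:robust} with $t=2t_3$ and $\beta=1/8$ bounds it by $\Nul(32St_3)=O(W/p)\le\delta W/4$.

For (V2) at a given $t$, \eqref{eq:nul} bounds the sum of the expected nullities by $\E r(R(2t))\le2tMSW$. The total size is therefore at most $4MW/C$, or $\delta W/4$ over the three values of $t$.

For (V3), let $P_j\subseteq Q_j$ attain the deficits over a set $R$. Since $O$ is a witness,
\[
\textstyle\sum_jw(P_j)\le f(\bigcup_jP_j)\le f(R)+\sum_jf_R(P_j).
\]
So the deficits sum to at most $f(R)$, and the total size is at most $2\E f(R(2t_0))/\eta\le\delta W/4$.
\end{proof}

\section{Iteration by rounding or cutting}\label{sec:iterate}

Let $x\in\mathbb{R}^V$ satisfy $\sum_ew_ex_e=W$ and $x_e\ge n^{-O(1)}$ for all $e$. A \emph{cut} for $x$ is a vector $c\in[0,1]^V$ with $\langle c,x\rangle\ge c(O)+\delta W$. The procedure in Figure~\ref{fig:roc} either wins or finds a cut.

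It maintains a context $\nu$ and a graph $G$ on $V$, possibly with loops, both of which only grow. We write $a\sim b$ for adjacency, and $\Gamma(P)$ for the set of items adjacent to an item of $P$. Let
\[
d(e)=\sum_{a\sim e}w_ax_a,\qquad\Psi=\sum_ex_e\min\{d(e),(D+1)p\}.
\]

\begin{figure}[ht]
\centering
\fbox{\begin{minipage}{0.9\textwidth}
\texttt{round-or-cut}$(x)$
\begin{enumerate}[nosep]
\item $\nu\gets0$, and $G\gets$ the edgeless graph on $V$
\item repeat $K$ times (a \emph{phase})
\begin{enumerate}[nosep]
\item if $\Psi>(1+\eps)pW$, record thin candidates and return the degree cut
\item $A\gets\{e:d(e)\le Dp\}$
\item for $j=0,\dots,J$: build level $j$ by doubling, adding it to $\nu$; if $\ell_j>3\delta$, record thin candidates and return the leftover cut
\item record candidates by selection and repair (Sections~\ref{sec:select} and~\ref{sec:repair})
\item add the conflicts of $\nu$ to $G$
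\end{enumerate}
\end{enumerate}
\end{minipage}}
\caption{Rounding $x$, or separating it from the witness.}\label{fig:roc}
\end{figure}

\subsection{Conflicts}

Two items $a,b$ on elements of $\cN_i$, possibly equal, \emph{conflict in $\cM_i$} if
\[
\Pr\big[r_i(R(t_1)\cup\{a,b\})\le r_i(R(t_1))+1\big]\ge\theta_0
\]
and each of them is spanned by $R(t_2)$ in $\cM_i$ with probability at most $1/8$. Step (e) estimates these probabilities. It adds all conflicting pairs, and only pairs that meet the conditions with $\theta_0/2$ and $1/4$ in place of $\theta_0$ and $1/8$.

\begin{lemma}\label{lem:claw}
Let $O'$ be as in Lemma~\ref{lem:safe} for the current context. Then every item has at most $p$ neighbors in $O'$.
\end{lemma}
\begin{proof}
Suppose $e$ was joined to distinct $o,o'\in O'$ through the same $\cM_i$. Consider the context at the time the later edge was added. The sample $R=R(t_2)$ consists of $8/\theta_0$ copies of $R(t_1)$. So each of $\{e,o\}$ and $\{e,o'\}$ has rank at most $1$ over $R$ with probability at least $1-\exp(-4)$. Also, $e$ is not spanned with probability at least $3/4$. With probability at least $0.7$ all three events occur, and then $R+e$ spans both $o$ and $o'$. Thus $\{o,o'\}$ has positive nullity over $R$ with probability at least $0.7$, which contradicts its safety.
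\end{proof}

\subsection{Offers by doubling}

Level $j$ produces a measure $\nu_j$ on blocks and a measure $\mu_j$ on \emph{offers}, which are sets of $s_j$ items. Each offer $T$ of level $j-1$ is a parent for level $j$, with region $U_T=\Gamma(T)\cap A$, and we put $Z_j=Dps_{j-1}$. Level $0$ has one dummy parent $\bot$, with $\mu_{-1}(\bot)=1$, $U_\bot=A$ and $Z_0=W$. In all cases $x(U_T)\le Z_j$.

For each parent $T$ we compute weights $y_T(Q)\ge0$ on the blocks $Q\subseteq U_T$, subject to the capacities
\[
\load_T(e):=\textstyle\sum_{Q\ni e}y_T(Q)\le Sx_e/Z_j .
\]
Summing over $e$ shows that $y_T$ has mass at most $1$. Let $\nu_j=\sum_T\mu_{j-1}(T)\,y_T$. We obtain $\mu_j$ from $\nu_j$ by taking a uniformly random $s_j$-subset of each block. Both measures have mass at most $1$.

Call $e$ \emph{saturated} for $T$ if its load is at least half its capacity. Choose $\zeta=n^{-O(1)}$ so small that giving all blocks weight $\zeta$ respects the capacities and has total mass at most $n^{-3}$. We run the test, give weight $\zeta$ to each pair $(T,Q)$ whose block is accepted, and freeze the other pairs at zero. Then we repeat the following step until all pairs are frozen.
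\begin{quote}
Run the test on the current context, which includes the current $\nu_j$. Freeze each pair $(T,Q)$ such that $Q$ is rejected or contains an item saturated for $T$. Double $y_T(Q)$ for all unfrozen pairs.
\end{quote}
Let $L_T\subseteq U_T$ be the items left unsaturated for $T$. The \emph{leftover} of the level is $\ell_j=\sum_T\mu_{j-1}(T)\,x(L_T)/Z_j$.

\begin{lemma}\label{lem:double}
Doubling respects the capacities, ends after $O(\log n)$ steps, and keeps $\nu$ regular. At the end, no block inside $L_T$ is safe. For every $e\in A$,
\begin{equation}\label{eq:marg}
\sum_{T:\,e\in U_T}\mu_{j-1}(T)\le\frac{Z_j}{W},\qquad\sum_{T\ni e}\mu_j(T)\le\frac{s_jx_e}{W}.
\end{equation}
\end{lemma}
\begin{proof}
A load grows only while it is below half its capacity, and then at most doubles. Each weight is at most $1$, so it doubles $O(\log n)$ times. A step replaces $\nu$ by at most $2\nu$ plus mass $n^{-3}$, and increases only accepted blocks. Hence $\nu$ stays regular. A block inside $L_T$ was frozen because it was rejected, so it was unsafe then and remains unsafe.

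The first inequality in \eqref{eq:marg} and the capacities imply the second. The first is an equality for $j=0$. For $j\ge1$ it follows from the second inequality for $j-1$, because $x(\Gamma(e))\le Dp$.
\end{proof}

\subsection{Cuts}

\begin{lemma}\label{lem:cut}
If \texttt{round-or-cut} returns in step \textup{(a)} or \textup{(c)}, then with high probability a thin candidate wins or we can compute a cut.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:thin} we may assume that the set $O'$ of Lemma~\ref{lem:safe} exists for the current context.

The \emph{degree cut} is $c_e=\min\{1,d(e)/((D+1)p)\}$. It has $\langle c,x\rangle>(1+\eps)W/(D+1)$. By Lemma~\ref{lem:claw}, $\sum_{o\in O'}d(o)\le pW$, so $c(O)\le W/(D+1)+\delta W$. This suffices because $2\delta\le\eps/(D+1)$.

The \emph{leftover cut} is $c_e=(W/Z_j)\sum_{T:\,e\in L_T}\mu_{j-1}(T)$, which is at most $1$ by \eqref{eq:marg}. It has $\langle c,x\rangle=\ell_jW>3\delta W$. By Lemma~\ref{lem:double}, $|O'\cap L_T|<S$ for each $T$. Since $Z_j\ge p/4$, we get $c(O)\le\delta W+4SW/p\le2\delta W$.
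\end{proof}

Call a phase \emph{good} if it is completed and its step (e) increases $\Psi$ by at most $(D+1)pW/K$. We always have $0\le\Psi\le(D+1)pW$. So if all $K$ phases are completed, one of them is good. The next two sections prove the following.

\begin{theorem}\label{thm:round}
In a good phase, the candidate of step \textup{(d)} has expected score at least $(4-O(\eps))W/p$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:flat}]
Maintain a distribution $q$ on $V$, initially uniform, and call \texttt{round-or-cut} with $x_e=Wq_e/w_e$. If it returns a vector $c$, multiply each $q_e$ by $\exp(-\delta c_e/(2w_e))$ and normalize. Stop when it returns no vector, or after $m>4\delta^{-2}\ln|V|$ calls, where $m=O(\log n)$. Throughout, $x_e\ge n^{-O(1)}$.

Suppose we do not win. By Lemma~\ref{lem:cut} and Theorem~\ref{thm:round}, all $m$ calls return cuts. Consider the losses $c_e/w_e\in[0,1]$. In each call, the average loss under $q$ exceeds by at least $\delta$ the average loss under the distribution on $O$ proportional to $w$. But the regret is at most $\delta m/2+2\delta^{-1}\ln|V|<\delta m$, a contradiction. Each call takes $O(\log n)$ rounds.
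\end{proof}

\section{Selecting offers}\label{sec:select}

Fix a phase that reaches step (d). This section makes no queries. For $z\ge0$ supported on $A$, define
\[
\Phi(z)=2\langle w,z\rangle-z^{\top}Hz,\qquad
H_{ab}=\sqrt{w_aw_b}\,[a\sim b]+\frac{\eps pw_a}{x_a}\,[a=b],
\]
and let $g=w-Hz$. We maintain $z\le x/(\eps p)$. For $e\in A$ this gives
\begin{equation}\label{eq:bounds}
\sum_{a\sim e}\sqrt{w_a}\,z_a\le\Lambda-1,\qquad(Hz)_e\le\Lambda w_e,\qquad\langle w,z\rangle\le\frac{W}{\eps p}.
\end{equation}
Keeping only the diagonal penalty term and maximizing over each coordinate, we also have
\begin{equation}\label{eq:phimax}
\Phi(z)\le\sum_{e\in\supp z}\frac{w_ex_e}{\eps p}\le\frac W{\eps p}.
\end{equation}

We start with $z=x/p$ on $A$. As $\Psi\le(1+\eps)pW$, the items outside $A$ have $\sum w_ex_e\le2BW/D=\eps W$. Using $\sqrt{w_aw_b}\le(w_a+w_b)/2$, the edges contribute at most $\Psi/p^2$ to $z^\top Hz$. So initially
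\[
\Phi\ge\big(2(1-\eps)-(1+\eps)-\eps\big)W/p=(1-4\eps)W/p .
\]

\begin{lemma}\label{lem:balance}
If $\Phi(z)\ge0$, then $O(1)$ simultaneous updates $z_e\gets z_e(1+g_e/(\Lambda w_e))$ reach a vector with $\sum_ez_e|g_e|\le\xi W/p$. They preserve the support and the bound $z\le x/(\eps p)$, and do not decrease $\Phi$.
\end{lemma}
\begin{proof}
Let $v=\eps pz_e/x_e\le1$. Then $1-\Lambda\le g_e/w_e\le1-v$. So $z_e$ stays positive, and $v$ becomes at most $v(2-v)\le1$. Let $\Delta$ be the change in $z$. Since $H$ is symmetric and nonnegative,
\[
\Delta^\top H\Delta\le\sum_ez_e(Hz)_e\Big(\frac{g_e}{\Lambda w_e}\Big)^2\le\sum_e\frac{z_eg_e^2}{\Lambda w_e}=\langle g,\Delta\rangle .
\]
Hence $\Phi$ increases by $2\langle g,\Delta\rangle-\Delta^\top H\Delta\ge\langle g,\Delta\rangle$. While $\sum_ez_e|g_e|>\xi W/p$, Cauchy--Schwarz and \eqref{eq:bounds} show that this is at least $\eps\xi^2W/(\Lambda p)$. Now use \eqref{eq:phimax}.
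\end{proof}

A set $P$ is \emph{uniform} if it is a nonempty subset of $\supp z$ whose items all have the same weight. Put $u_e=\sqrt{w_e}\,z_e$. For uniform $P$ and $e\in\Gamma(P)$, let $b_e=u(\Gamma(e)\setminus\Gamma(P))$, and define
\[
\cost(P)=\sum_{e\in\Gamma(P)}u_e\big(\sqrt{w_e}-b_e\big).
\]
Call a uniform set $P$ \emph{cheap} if $\cost(P)\le(1/4+\eps)w(P)$. Writing $z_N$ for the restriction of $z$ to $N$, direct expansion gives
\begin{align}
\Phi(z)-\Phi(z-z_N)&=2\langle g,z_N\rangle+z_N^\top Hz_N&&\text{for every }N,\label{eq:drop}\\
z_N^\top Hz_N&=\cost(P)-\langle g,z_N\rangle&&\text{for }N=\Gamma(P).\label{eq:cost}
\end{align}

The following is the descent argument of~\cite{hm26}, adapted to our measures. The geometric mean in $H$ lets one quantity track both the neighborhood mass and the weight.

\begin{lemma}\label{lem:descent}
If $\Phi(z)\ge\eps W/p$, then for some $j$ the offers that contain a cheap set have $\mu_j$-mass at least $\delta/2$.
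\end{lemma}
\begin{proof}
For uniform $P$, let $\rho(P)=u(\Gamma(P))/w(P)$. An offer of level $j$ is \emph{promising} if it contains a uniform $P$ with $\rho(P)\le\Lambda(1+\eps)^{-j}$. Since $\cost(P)\le\sqrt B\,u(\Gamma(P))$, a set that is not cheap has $\rho(P)>1/(4\sqrt B)$. So every promising offer of level $J$ contains a cheap set. Suppose the lemma fails. We show by induction that the promising offers of level $j$ have mass at least $\sigma_j\geq\delta$, which is a contradiction for $j=J$.

For $j=0$, every singleton in $\supp z$ is promising by \eqref{eq:bounds}. By \eqref{eq:phimax}, $x(\supp z)\ge\eps^2W/B$. A saturated item has $\mu_0$-mass at least $x_e/(2W)$, and $\ell_0\le3\delta$. So the promising mass is at least $(4\sigma_0-3\delta)/2\ge\sigma_0$.

For the inductive step, the promising offers $T$ of level $j$ that contain no cheap set have mass at least $\sigma_j/2$. Fix such a $T$ and the corresponding $P$. Let $\beta=1/4+\eps/2$ and
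\[
X=\{e\in\Gamma(P)\cap\supp z:\ \sqrt{w_e}-b_e\ge\beta/\rho(P)\}.
\]
The items outside $X$ contribute at most $\beta w(P)$ to $\cost(P)$. Hence $\sum_{e\in X}w_ez_e\ge\eps/2$, and so $x(X)\ge\eps^2p/(2B)$. Let $X_T\subseteq U_T$ be the part of $X$ of a single weight $w'$ that has the most $x$-mass. Then $x(X_T)\ge\eps^2p/(2Bh)$.

Consider any $P'\subseteq X_T$ with $|P'|\ge4\Lambda s_j/\eps$. We have $u(\Gamma(P'))\le u(\Gamma(P))+\sum_{e\in P'}b_e$, and $u(\Gamma(P))\le\Lambda s_j\le\eps|P'|/4$. Dividing by $|P'|$ gives
\[
w'\rho(P')+\beta/\rho(P)\le(1+\eps/4)\sqrt{w'} .
\]
By the inequality of arithmetic and geometric means,
\[
\rho(P')\le\frac{(1+\eps/4)^2}{4\beta}\,\rho(P)\le\frac{\rho(P)}{1+\eps}.
\]
Thus every child of $T$ with at least $4\Lambda s_j/\eps$ items of $X_T$ is promising.

Given $T$, the children that contain a given saturated item $e$ have mass at least $s_{j+1}x_e/(2Z_{j+1})$. So the integral of $|T'\cap X_T|$ over these parents $T$ and their children $T'$ is at least
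\[
\frac{s_{j+1}}2\Big(\frac{\sigma_j}2\cdot\frac{\eps^2}{2BhDs_j}-\ell_{j+1}\Big)\ge\frac{s_{j+1}}{2}(8\sigma_{j+1}-3\delta)\ge2\sigma_{j+1}s_{j+1}.
\]
The pairs $(T,T')$ have total mass at most $1$, and $|T'|=s_{j+1}$. Hence those with $|T'\cap X_T|\ge\sigma_{j+1}s_{j+1}$ have mass at least $\sigma_{j+1}$. Finally, $\sigma_{j+1}s_{j+1}\ge4\Lambda s_j/\eps$.
\end{proof}

\paragraph{The selection:}
Draw $t_0/\lambda$ independent \emph{batches}. A batch is a Poisson sample of blocks with intensity $\lambda(W/p)\nu_j$ for each level $j$, together with a random offer inside each block. Process the batches in order, stopping if $\Phi<\eps W/p$. Before a batch, apply Lemma~\ref{lem:balance}. Then, from each offer in the batch that contains a cheap set, \emph{select} one such set $P$. Finally set $z$ to zero on $\Gamma(P)$ for all selected $P$. Sets selected in different batches are never adjacent.

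\begin{lemma}\label{lem:select}
The selected sets have expected total weight at least $(4-O(\eps))W/p$.
\end{lemma}
\begin{proof}
Condition on $z$ just before a batch. By \eqref{eq:marg}, for $e\in A$, the offers of the batch that have an item adjacent to $e$ have intensity at most $\lambda\kappa$. Let $P_l$ be the selected sets, and let $N_l=\Gamma(P_l)$. By \eqref{eq:drop}, \eqref{eq:cost} and $H\ge0$, the potential drops by at most
\[
\sum_l\cost(P_l)+3\sum_l\sum_{e\in N_l}z_e|g_e|+\sum_{l\ne l'}z_{N_l}^\top Hz_{N_{l'}} .
\]
The second term has expectation at most $3\lambda\kappa\xi W/p$. The third has expectation at most $(\lambda\kappa)^2z^\top Hz\le(\lambda\kappa)^2\Lambda W/(\eps p)$. Over all batches these terms total at most $\eps W/p$, as $\lambda$ and $\xi$ are small. If $Y$ is the selected weight, then
\[
(1/4+\eps)\,\E Y\ge(1-5\eps)W/p-\E\Phi_{\mathrm{final}} .
\]
If $\Pr[\Phi_{\mathrm{final}}\ge\eps W/p]\le\eps^2$, then $\E\Phi_{\mathrm{final}}\le2\eps W/p$ by \eqref{eq:phimax}, and we are done. Otherwise each batch is processed with probability at least $\eps^2$. Lemma~\ref{lem:descent} then gives $\E Y\ge\eps^2t_0(\delta/2)W/p\ge4W/p$.
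\end{proof}

\section{Repairing dependencies}\label{sec:repair}

Let $\nu$ be the context in step (d). By estimation, we \emph{flag} every block $Q$ with
\[
\max_i\Pr[\nul_i(Q\mid R(t_2))>0]>\theta ,
\]
and only blocks for which this maximum is at least $\theta/2$. We then discard selected sets in three steps.
\begin{enumerate}[label=(R\arabic*),nosep]
\item Discard a set if its block is flagged.
\item Discard a set if its offer is adjacent to another offer of the same batch.
\item Discard, all at once, the sets with positive nullity over the union of the other remaining sets.
\end{enumerate}
The union $I$ of the surviving sets is independent, and it is the candidate of step (d). To bound the loss in (R3), we first show that a dependency is usually caused by a single other offer. We then show that it is usually caused by a single pair of items.

\subsection{One offer is responsible}

\begin{lemma}\label{lem:boost}
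Let $\Pi(t)$ be a Poisson sample of intensity $t\pi$, where $\pi$ is a measure on a finite set. Let $\cE$ be an increasing event, let $t_1\ge3t_0$, and let $\gamma=\Pr[\Pi(t_0+t_1)\in\cE]$. Call $v$ a \emph{booster} if $\Pr[\Pi(t_1)+v\in\cE]\ge1/8$. Then
\[
\Pr[\Pi(t_0)\in\cE]\le t_0\,\pi(\text{boosters})+2(t_0/t_1)^2\gamma+32\gamma^2 .
\]
\end{lemma}
\begin{proof}
We may assume $\emptyset\notin\cE$. Let $X=\Pi(t_0)$ and $R=\Pi(t_1)$ be independent. Let $\cB(R)=\{v:R+v\in\cE\}$, and say that $R$ \emph{explains} $X$ if $X$ has a point in $\cB(R)$.

Condition on the combined sample $Y$, with repeated points labeled distinctly. Then $X$ contains each point of $Y$ independently with probability $q=t_0/(t_0+t_1)\le1/4$. Consider the family of all $X\subseteq Y$ that lie in $\cE$ and are not explained by $Y\setminus X$. Any two members $X,X'$ share at least two points. Indeed, otherwise $X'\subseteq(Y\setminus X)+v$ for some $v\in X$, and then $Y\setminus X$ explains $X$. So the family has measure at most $q^2$ by Theorem~\ref{thm:ak}, and it is empty unless $Y\in\cE$. By Markov's inequality, the probability that $X$ lies in $\cE$ and is explained by less than half of the $R$ is at most $2q^2\gamma$.

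The probability that $X$ contains a booster is at most $t_0\pi(\text{boosters})$.

There remain the $X$ that have no booster and are explained with probability at least $1/2$. Two independent samples $R,R'$ both explain such an $X$ with probability at least $1/4$. The first point of $X$ in $\cB(R)$ also lies in $\cB(R')$ with probability less than $1/8$. So with probability at least $1/8$, $X$ has distinct points $v\in\cB(R)$ and $v'\in\cB(R')$.

For fixed $R$ and $R'$, the probability over $X$ of two such points is at most $\phi(R)\phi(R')$, where $\phi(R)=\min\{1,t_0\pi(\cB(R))\}$. Since $\min\{1,a\}\le2(1-\exp(-a))$, we have $\E\phi(R)\le2\gamma$. Hence these $X$ have probability at most $8(2\gamma)^2$.
\end{proof}

\subsection{One pair of items is responsible}

\begin{lemma}\label{lem:pair}
Let $Q$ and $Q'$ be disjoint independent sets of a matroid, and let $k$ be the nullity of $Q\cup Q'$. Let $T\subseteq Q$ and $T'\subseteq Q'$ be independent random subsets of size at most $s$. Suppose each contains any given element with probability at most $s/S$, and any given pair with probability at most $(s/S)^2$. Then $T\cup T'$ contains a circuit of size at least $3$ with probability at most $C_sk/S^3$, where $C_s=2^{s+1}(s+1)^ss^3$.
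\end{lemma}
\begin{proof}
A matroid of nullity $m$ has fewer than $(s+1)^m$ circuits of size at most $s$. Indeed, fix one such circuit. Every other circuit avoids one of its elements, and deleting that element lowers the nullity. The bound follows by induction.

By symmetry it suffices to bound, by half the stated amount, the probability of a circuit with at least two elements in $T$. The set $Q'$ has a basis over $Q$ that omits $k$ elements. Unless $T'$ contains one of them, which has probability at most $ks/S$, the set $Q\cup T'$ is independent.

Now fix $T'$. There are at most $2^s$ choices for the part $P'$ of the circuit that lies in $T'$. After contracting $P'$, the set $Q$ has nullity at most $s$, and the rest of the circuit is a circuit in $Q$ of size between $2$ and $s$. There are at most $(s+1)^s$ of these, and each lies in $T$ with probability at most $(s/S)^2$.
\end{proof}

\subsection{Putting the bounds together}

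\begin{lemma}\label{lem:repair}
In a good phase, the discarded sets have expected total weight at most $\eps W/p$.
\end{lemma}
\begin{proof}
A selected set weighs at most $sB$. So it suffices to bound the expected number of discards of each kind by a sufficiently small multiple of $W/p$. The batches together form a Poisson sample of blocks with intensity $t_0(W/p)\sum_j\nu_j$, and $\sum_j\nu_j\le\nu$.

\emph{Step \textup{(R1)}.} For each flagged block, fix an index $i$ attaining the maximum. Sample the flagged blocks at intensity $t_3$, and keep a block if it has nullity zero over its predecessors in its own $\cM_i$. By (V1), each is kept with probability at least $3/4$. The kept blocks satisfy the hypotheses of Lemma~\ref{lem:robust} with $t=t_2$ and $\beta=\theta/2$. With Lemma~\ref{lem:total}, this gives
\[
\nu(\text{flagged})\le2(Lt_2)^2MCS/t_3 ,
\]
which is small by the choice of $t_3$.

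\emph{Step \textup{(R2)}.} A given offer is adjacent to another offer of its batch with probability at most $s\lambda\kappa$. So the expected number of discards is at most $t_0(J+1)s\kappa\lambda\,W/p$, which is small by the choice of $\lambda$.

\emph{Step \textup{(R3)}, new edges.} Let $G'$ be the graph after step (e), with neighborhoods $\Gamma'$. For $e\in A$, let $m_e=\min\{p,\,x(\Gamma'(e)\setminus\Gamma(e))\}$. Step (e) increases $\Psi$ by at least $\sum_{e\in A}x_em_e$. By \eqref{eq:marg}, the offers containing an item $a$ have intensity at most $\kappa'x_a/p$, where $\kappa'=t_0(J+1)s$. So the expected number of offers joined to another offer by an edge of $G'\setminus G$ is at most
\[
\sum_{e\in A}\frac{\kappa'x_e}p\cdot\frac{\kappa'm_e}p\le\frac{\kappa'^2(D+1)}K\cdot\frac Wp .
\]
This is small by the choice of $K$.

\emph{Step \textup{(R3)}, the remaining case.} Consider any other set $P$ discarded in (R3), with offer $T$ and unflagged block $Q$. The other remaining sets avoid $\Gamma'(P)$. So for some $i$ the following increasing event $\cE$ occurs: $P$ has positive nullity in $\cM_i$ over the union of the sets $T'\setminus\Gamma'(P)$, where $T'$ ranges over the other offers with unflagged blocks. We take a union bound over $i$ and the at most $2^s$ subsets $P$ of $T$. By the Mecke formula we may fix $Q,T,P,i$ and apply Lemma~\ref{lem:boost}. Let
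\[
\bar n_i(Q)=\E\nul_i(Q\mid R(2t_1)).
\]
In Lemma~\ref{lem:boost} we then have $\gamma\le\min\{\theta,\bar n_i(Q)\}$. It remains to bound the mass of the boosters.

Write $R=R(t_1)$. Let $\cB$ be the set of blocks $Q'$ with $\Pr[\nul_i(Q\mid R\cup Q')>0]\ge1/8$, and let $b=t_1(W/p)\nu(\cB)$. View $R(2t_1)$ as $R$ plus an independent copy. Since $Q$ is unflagged, $(1-\exp(-b))/8\le\theta$, and so $\exp(-b)\ge1/2$. Considering the event that the copy contains exactly one block of $\cB$, we get
\begin{equation}\label{eq:rate}
t_1\frac Wp\sum_{Q'\in\cB}\nu(Q')\,\E\nul_i(Q\mid R\cup Q')\le2\bar n_i(Q).
\end{equation}

Suppose the offer $T'$ with block $Q'$ is a booster. Then $Q'\in\cB$. Contract $R$ in $\cM_i$, and regard items of $Q$ and $Q'$ as distinct even if they coincide. With probability at least $1/8-2\theta\ge1/10$, both $Q$ and $Q'$ are independent after the contraction, while $P\cup(T'\setminus\Gamma'(P))$ contains a circuit. Such a circuit meets both blocks.

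A given pair $a\in P$, $a'\in T'\setminus\Gamma'(P)$ is a circuit with probability less than $\theta_0$. Otherwise it would be a conflict, because both blocks are unflagged, and so it would be an edge of $G'$. As $s^2\theta_0=1/20$, with probability at least $1/20$ both blocks are independent and $T\cup T'$ contains a circuit of size at least $3$.

Now average over the random choices of $T\subseteq Q$ and $T'\subseteq Q'$, and apply Lemma~\ref{lem:pair} for each $R$. The probability that $T'$ is a booster for some $P\subseteq T$ is at most $20C_sS^{-3}\,\E\nul_i(Q\mid R\cup Q')$. By \eqref{eq:rate}, the booster term of Lemma~\ref{lem:boost} is therefore at most $40C_sS^{-3}(t_0/t_1)\bar n_i(Q)$ on average over $T$.

Finally, sum over $i$ and $Q$ using Lemma~\ref{lem:total}. The expected number of these discards is at most
\begin{align*}
&t_0\frac Wp\cdot2^s\Big(\frac{40C_st_0}{S^3t_1}+\frac{2t_0^2}{t_1^2}+32\theta\Big)\cdot8t_1MCS^2\\
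&\qquad=2^{s+3}t_0MC\Big(\frac{40C_st_0}S+\frac{2t_0^2S^2}{t_1}+32\theta t_1S^2\Big)\frac Wp .
\end{align*}
The three terms are small by the choices of $S$, $t_1$ and $\theta$, in that order.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
By Lemmas~\ref{lem:select} and~\ref{lem:repair}, $\E w(I)\ge(4-O(\eps))W/p$. Order the blocks of all the batches as in Section~\ref{sec:blocks}. By submodularity, each surviving set adds to $f(I)$ at least its weight minus the deficit of its block over the preceding blocks. By (V3), the deficits of all blocks sum to at most $t_0(J+1)\eta SW/p=\eps W/p$ in expectation. Since $|I|\le w(I)$, we get $\E\score(I)\ge(1-\eps)\E w(I)-\eps W/p$.
\end{proof}

\section{From bounded to arbitrary weights}\label{sec:amplify}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove the ratio $(4-O(\eps))/p$, which suffices after rescaling $\eps$. Delete the loops, and let $F=\max_ef(e)$. Consider the weights $F(1+\eps)^{-j}$, $j\ge0$, down to $\eps F/n$. Split them into consecutive bands of $k$ weights, where $k$ is the least integer with $(1+\eps)^k\ge\eps^{-2}$. Let $m=\lceil1/\eps\rceil$.

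For each \emph{shift} $a\in\{1,\dots,m\}$, in parallel, delete the bands whose index is congruent to $a$ modulo $m$. The remaining runs of weights are the \emph{classes}. There are $O(\log n)$ classes, each with at most $h=km$ weights. Let $u_c$ and $v_c$ be the least and greatest weights of class $c$, where the classes are numbered from heaviest to lightest. The gaps ensure that $\sum_{c>c'}v_c\le2\eps^2u_{c'}$.

Process the classes in order. Let $I_{<c}$ be the set found before class $c$. Apply Theorem~\ref{thm:flat} to the matchoid contracted by $I_{<c}$ and the function $f_{I_{<c}}$, dividing the function and the weights by $u_c$. Add the output $I_c$ to the solution. At the end, return the best solution over all shifts. This takes $O(\log^3n)$ rounds.

Suppose that every shift yields value less than $4\OPT/p$, since otherwise we are done. The union $I^*$ of their solutions then has $f(I^*)\le4m\OPT/p\le\eps\OPT$. Order an optimal set arbitrarily. Give each of its elements its marginal value over $I^*$ and the earlier elements, rounded down to one of our weights, and drop the element if there is no such weight. The total weight is at least $(1-O(\eps))\OPT$. By submodularity, every subset $P$ satisfies $w(P)\le f_{I'}(P)$ for all $I'\subseteq I^*$.

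Fix a shift that deletes at most a $1/m$ fraction of this weight. Let $I$ be its solution, and let $O_c$ be the optimal elements in class $c$. By \eqref{eq:nul}, removing at most $p|I_{<c}|$ elements makes $O_c$ independent in the contracted matchoid, and hence a witness. The guarantee of Theorem~\ref{thm:flat} holds for all witnesses at once, including the empty one. So
\[
f_{I_{<c}}(I_c)\ge\frac{4-O(\eps)}p\,w(O_c)-4v_c|I_{<c}|
\qquad\text{and}\qquad
\eps u_c|I_c|\le f_{I_{<c}}(I_c).
\]
The second inequality gives
\[
\sum_cv_c|I_{<c}|\le2\eps^2\sum_{c'}u_{c'}|I_{c'}|\le2\eps f(I).
\]
Summing the first inequality over $c$ now yields $(1+8\eps)f(I)\ge(4-O(\eps))\OPT/p$. Depth and work are bounded in the next section.
\end{proof}

\section{Implementation details regarding estimation and depth}\label{sec:impl}

The runs with $W<p/4$ can be skipped, so we may assume $p\le4Bn$. In particular $n$ is large, and there are $O(n^2)$ nonempty matroids. The numbers of blocks, offers and pairs $(T,Q)$ are $n^{O(1)}$, so all measures can be stored explicitly.

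\paragraph{Estimation:}
The test, the conflicts and the flags depend on expectations of quantities in $[0,O(n)]$. Each quantity is determined by $n^{O(1)}$ nonadaptive queries involving one sample $R(t)$, and each threshold is at least a positive constant. By Hoeffding's inequality and a union bound, $n^{O(1)}$ fresh samples estimate all of them to additive error $1/n$ in one round, with high probability. We condition on this event throughout.

The test accepts a set when its estimates for $2\nu$ meet (V1)--(V3) with $\alpha=3/4$. It therefore accepts all safe sets, and accepted sets are $\frac78$-valid for $2\nu$. A further measure of mass $n^{-3}$ contributes a block to the sample with probability $O(n^{-2})$. This changes each expectation by $O(1/n)$, so accepted sets remain valid. Conflicts and flags are decided in the same way, using the midpoints of their two thresholds.

\paragraph{Depth:}
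A doubling step, a cut and a multiplicative update each consist of sums and comparisons over polynomially many terms. The selection has $O(1)$ batches. Each batch uses $O(1)$ matrix--vector products and an exhaustive search inside offers of constant size. The repair, the thin candidates and the scores take $O(1)$ rounds of queries. Samples have expected size $O(n)$ and can be drawn and ordered in parallel. Each of the $O(\log^3n)$ steps thus has polylogarithmic depth and polynomial work. This completes the proof of Theorem~\ref{thm:main}.

\appendix
\section{Preliminaries}\label{app:prelim}

\subsection{Submodular functions}

A function $f:2^\cN\to\mathbb{R}$ is \emph{normalized} if $f(\emptyset)=0$, and \emph{monotone} if $f(P)\le f(Q)$ for $P\subseteq Q$. It is \emph{submodular} if $f(P)+f(Q)\ge f(P\cup Q)+f(P\cap Q)$ for all $P,Q$. If $f$ has all three properties, then so does $f_R$, and $f_R(Q)$ is nonincreasing in $R$.

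\subsection{Combinatorial constraints}

A \emph{matroid} is a nonempty family of independent sets, closed under subsets, in which a smaller independent set can always be extended by an element of a larger one. The \emph{rank} of a set is the size of its largest independent subset, and its \emph{nullity} is its size minus its rank. The rank is monotone and submodular. A set \emph{spans} an element if adding the element leaves its rank unchanged. A \emph{circuit} is a minimal dependent set. \emph{Contracting} $R$ gives the matroid with rank function $Q\mapsto r_i(Q\cup R)-r_i(R)$. We contract a matchoid by contracting each of its matroids.

\subsection{Probabilistic tools}

For a Poisson sample $\Pi$ of intensity $\pi$ on a finite set, the \emph{Mecke formula} states that
\[
\textstyle\E\sum_{v\in\Pi}\varphi(v,\Pi-v)=\sum_v\pi(v)\,\E\varphi(v,\Pi)
\]
for every nonnegative $\varphi$. \emph{Harris's inequality} states that two bounded nonincreasing functions of $\Pi$ are nonnegatively correlated. See~\cite{lp} for both.

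For $m$ loss vectors in $[0,1]^V$, multiplicative weights with rate $\alpha\le1$ incurs total loss at most that of any fixed distribution plus $\alpha m+\alpha^{-1}\ln|V|$; see~\cite{ahk}.

We also use the following case of the weighted Ahlswede--Khachatrian theorem.

\begin{theorem}[\cite{ak,f08}]\label{thm:ak}
Let $\mathcal F$ be a family of subsets of a finite set such that $|X\cap X'|\ge2$ for all $X,X'\in\mathcal F$. If a random set contains each point independently with probability $q<1/3$, then it lies in $\mathcal F$ with probability at most $q^2$.
\end{theorem}

\end{document}
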